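# Logarithmic memory and polynomial-time sampling for random circuits with non-unital noise

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that a random quantum circuit on $n$ qubits, with any fixed non-unitary single-qubit noise and any architecture, forgets its input in trace distance after $O(\log n)$ layers. This establishes the logarithmic effective depth conjectured by Lee, Ghosh, Oh, Noh, Fefferman and Jiang. It gives a polynomial-time classical sampler in one dimension for every such noise and every depth.

In every fixed dimension, we give a polynomial-time sampler and prove exponential decay of conditional mutual information, provided the non-unital part of the noise is small and the depth exceeds a constant. This covers two-dimensional random circuit sampling with arbitrarily weak constant amplitude damping.

## 1. Introduction

### 1.1 The model

An *architecture* specifies, for each layer $s=1,\dots,L$, a partition of the $n$ qubits into pairs and singletons. Each part $g$ receives an independent random gate from a unitary 2-design, such as the Haar measure or the Clifford group. Let $\mathcal U_s$ be the unitary channel of layer $s$, and let $\mathcal N$ be a single-qubit channel. The circuit is
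$$
\Phi=\mathcal U_L\,\mathcal N^{\otimes n}\,\mathcal U_{L-1}\cdots\mathcal N^{\otimes n}\,\mathcal U_1 .
$$
The architecture is *$d$-dimensional* if the qubits are sites of $\mathbb Z^d$ and all pairs are nearest neighbours. No periodicity is assumed.

In the sampling problem, the input is a product state and each qubit is measured with a POVM $\{F_0,F_1\}$, where $F_0,F_1\ne0$. Taking $F_x=\mathcal N^*(|x\rangle\langle x|)$ includes a last layer of noise. Let $p$ be the output distribution.

An *$\varepsilon$-sampler*, for $0<\varepsilon\le 1/2$, is a classical algorithm that is given the circuit and samples from a distribution $\hat p$ with $\mathbb E\,\mathrm{TV}(p,\hat p)\le\varepsilon$. The expectation is over the gates. Markov's inequality turns this into a guarantee for most circuits.

Write $\mathcal N(I)=I+t\cdot\sigma$ and $\mathcal N(u\cdot\sigma)=(Tu)\cdot\sigma$, where $\sigma$ is the vector of Pauli matrices. Set
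$$
\tau=|t|,\qquad a=\tau^2/3,\qquad \lambda=\|T\|_F^2/3,\qquad b=1-a-\lambda .
$$
The number $\tau$ measures non-unitality. The *noise strength* $b$ is positive for every non-unitary channel (Lemma 4). Amplitude damping of rate $\gamma$ has $\tau=\gamma$ and $b=(4\gamma-2\gamma^2)/3$.

### 1.2 Previous results

For depolarizing noise, Aharonov, Gao, Landau, Liu and Vazirani [1] gave a polynomial-time sampler for random circuits that anticoncentrate. Nelson, Rajakumar, Yin, Zhang and Gullans [2] gave one for all geometrically local unital circuits with depolarizing noise, above a constant depth.

Non-unital noise behaves differently. It destroys anticoncentration [3], and specially designed circuits can use it to compute fault-tolerantly [4, 5]. The best results known to us are the following.

- **Mele et al. [6]** proved logarithmic effective depth for expectation values. In trace distance, their bound requires depth $\Omega(n)$, or noise above a threshold. They state efficient sampling as an open problem.
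- **Lee et al. [7]** *assumed* exponential decay of conditional mutual information (CMI). They deduced effective depth $O(\log^d n)$, a polynomial-time sampler for $d=1$, and a quasi-polynomial sampler for $d\ge2$. They conjectured that the effective depth is $O(\log n)$.
- **Pu, Wang, Dong, Wu and Lv [8]** gave unconditional samplers for strong noise. For arbitrary gates and channels close to a reset channel, their running time is $\exp O(\log^d((n+L)/\varepsilon))$. For one-dimensional Haar-random circuits, they obtain polynomial time for amplitude damping with $\gamma\ge0.60$. They leave open lower noise rates, polynomial time in two dimensions, and whether random gates help for $d\geq 2$.

For weak non-unital noise in one dimension, Wei et al. [9] gave numerical evidence for efficient sampling.

### 1.3 New results

Throughout, $\mathcal N$ is non-unitary and $D$ denotes relative entropy.

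**Theorem 1 (loss of memory).** For every architecture and all input states $\rho,\rho'$ chosen independently of the gates,
$$
\mathbb E\,D\big(\Phi(\rho)\,\|\,\Phi(I/2^n)\big)\le 2n\ln2\,(1-b/68)^{L-1}
$$
and
$$
\mathbb E\,\|\Phi(\rho)-\Phi(\rho')\|_1\le4\sqrt n\,e^{-b(L-1)/136}.
$$

For weak noise, the depth $b^{-1}\log n$ is optimal up to a constant. Indeed, with single-qubit gates and depolarizing noise, $|0^n\rangle$ and $|1^n\rangle$ remain distinguishable while $n(1-b)^{L-1}\gg1$.

**Corollary 2 (one dimension).** For $d=1$, every non-unitary $\mathcal N$ and every depth, there is an $\varepsilon$-sampler with running time $(n/\varepsilon)^{O(1/b)}$.

**Theorem 3 (every dimension).** For each $d$ there are constants $\tau_d>0$ and $C_d$ such that the following holds for every $d$-dimensional architecture, whenever
$$
\tau\le\tau_d\qquad\text{and}\qquad L\ge C_d\,b^{-1}\ln(2/b).
$$

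1. There is an $\varepsilon$-sampler with running time $\mathrm{poly}(L)\,(n/\varepsilon)^{C_d\ln^{2d}(2/b)}$.
2. For all disjoint sets of qubits $A,B,C$,
$$
\mathbb E\,I_p(A:C\mid B)\le C_d|A|\exp\Big(-\frac{\mathrm{dist}(A,C)}{C_d\ln^2(2/b)}\Big).
$$

Thus, in a fixed dimension, there is no noise threshold below which deep random circuit sampling becomes superpolynomially hard.

**What is not proved.** The constant $\tau_d$ given by the proof is very small, so Theorem 3 is an asymptotic statement and not a practical algorithm. For $d\ge2$, the sampler does not cover $\tau>\tau_d$ or depths below the stated constant. We give no sampler for all-to-all architectures. Theorem 1 has none of these restrictions.

### 1.4 Method and credits

The circuit is a product of independent random maps, as in the treatment of random repeated interactions by Bruneau, Joye and Merkli [10, 11]. In the Heisenberg picture, their independent random reduced dynamics operators share a deterministic invariant vector, even though the state keeps fluctuating. Splitting off this vector gives
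$$
M_1\cdots M_L=|\psi_{\mathcal S}\rangle\langle\theta_L|+\text{an exponentially decaying remainder},
$$
with constants that depend on the system.

Here the invariant vector is the identity operator, and $\Phi(I/2^n)$ plays the role of $\theta_L$. We make a similar splitting at every gate and measure the remainder by an entropy. The main observation is that the Heisenberg maps preserve the trace *on average*. They therefore form a quantum instrument whose outcome is the random gate, and data processing applies to them. The one-gate estimate adapts the entropy-difference argument of Gao, Junge, LaRacuente and Li [12] and the metric comparison of Gao and Rouzé [13].

For Theorem 3, we split off the identity on every wire. This is the Pauli path expansion [1], which we group into polymers, as in [2]. Second moments of the polymer weights are described by a version of the standard Markov chain on Pauli supports [14]. The weights are small only on average, so the usual convergence criteria for cluster expansions do not apply. We instead solve a linear program built from Kirkwood–Salsburg-type identities. The use of linear programs to determine marginals is due to Moitra [15].

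## 2. Preliminaries

We write $\mathrm{Tr}$ for the trace and $\mathrm{tr}$ for the normalized trace. For a gate $\mathcal U_g$ and non-identity Pauli strings $P,P'$ on $g$, the 2-design property gives
$$
\mathbb E\,\mathcal U_g(P)=0,\qquad
\mathbb E\,\mathcal U_g(P)\otimes\mathcal U_g(P')=\frac{\delta_{PP'}}{4^{|g|}-1}\sum_{Q\ne I}Q\otimes Q. \tag{1}
$$

**Lemma 4.** We have $b\ge0$, with equality only for unitary channels. If $\tau\le1/2$, then $\tau\le3b$ and $a\le\tau b$.

*Proof.* The first statement is also in [6]. We have $1-b=\frac13\sum_j\mathrm{tr}\,[\mathcal N^*(\sigma_j)^2]$ and $\|\mathcal N^*(\sigma_j)\|\le1$, so $b\ge0$. If $b=0$, then $\mathcal N^*(\sigma_j)^2=I$ for each $j$. The Pauli matrices then lie in the multiplicative domain of $\mathcal N^*$, so $\mathcal N^*$ is an automorphism.

For $\tau>0$, put $u=t/\tau$. Then $\tau+|T^{\mathsf T}u|=\|\mathcal N^*(u\cdot\sigma)\|\le1$. Also $\|T\|\le1$, so $\|T\|_F^2\le2+(1-\tau)^2$. Hence $3b\ge2\tau(1-\tau)\ge\tau$, and $a=\tau^2/3\le\tau b$. ∎

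## 3. Loss of memory

In this section, operators act on the $n$ qubits and a finite-dimensional reference system. Define
$$
h(X)=\mathrm{tr}\,X\ln X,\qquad \bar D(X\|Y)=\mathrm{tr}\,X(\ln X-\ln Y).
$$
For a gate on $g$, let
$$
E_g(X)=I_g\otimes\mathrm{tr}_gX,\qquad \Lambda_g=(\mathcal N^*)^{\otimes g}\,\mathcal U_g^* .
$$
Then $\bar D(X\|E_gX)=h(X)-h(E_gX)$. Unitality of $\mathcal N^*$ and (1) give
$$
\Lambda_gE_g=E_g,\qquad \mathbb E\,\Lambda_g=E_g. \tag{2}
$$

The map sending $X$ to the random matrix $\Lambda_gX$ is therefore completely positive and preserves the expected trace. Its adjoint, $Y\mapsto\mathbb E\,\Lambda_g^*Y$, is unital and completely positive on random matrices. Data processing and the Choi–Davis operator Jensen inequality give
$$
\mathbb E\,\bar D(\Lambda_gX\|\Lambda_gY)\le\bar D(X\|Y), \tag{3}
$$
$$
\ln\big(\mathbb E\,\Lambda_g^*\Lambda_gY\big)\ge\mathbb E\,\Lambda_g^*(\ln\Lambda_gY), \tag{4}
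$$
for deterministic $X,Y>0$. Put $\kappa=b/68$.

**Lemma 5 (one gate).** For $X\ge0$,
$$
\mathbb E\,h(\Lambda_gX)-h(E_gX)\le(1-\kappa)\big(h(X)-h(E_gX)\big).
$$

*Proof.* By continuity, assume $X>0$. Summing over all Pauli strings on $g$, we have $\sum_P\mathrm{tr}\,[((\mathcal N^*)^{\otimes g}P)^2]=(4-3b)^{|g|}$. Thus (1) gives
$$
\mathbb E\,\Lambda_g^*\Lambda_g=c\,\mathrm{id}+(1-c)E_g,\qquad
c=\frac{(4-3b)^{|g|}-1}{4^{|g|}-1}\in[0,1-b].
$$
For $0\le u\le1$, set
$$
X_u=uX+(1-u)E_gX,\qquad f(u)=\bar D(X\|X_u),\qquad \mathcal L=h(X)-\mathbb E\,h(\Lambda_gX).
$$
We must show that $\mathcal L\ge\kappa f(0)$.

Since $\mathbb E\,\Lambda_g^*\Lambda_gX_u=X_{cu}$, inequalities (4) and (3) give
$$
f(cu)\le h(X)-\mathbb E\,\mathrm{tr}\big[(\Lambda_gX)\ln\Lambda_gX_u\big]
=\mathcal L+\mathbb E\,\bar D(\Lambda_gX\|\Lambda_gX_u)\le\mathcal L+f(u).
$$
As $f(1)=0$, it follows that $f(c^m)\le m\mathcal L$ for every $m\geq 1$.

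Let $B=X-E_gX$, which is traceless. Taylor's formula for $s\mapsto h(X_s)$ gives
$$
f(u)=\int_u^1(1-s)\,G(X_s)\,ds,\qquad
G(Y)=\int_0^\infty\mathrm{tr}\big[(B(Y+\xi)^{-1})^2\big]\,d\xi\ \ge0 .
$$
So $f$ is non-increasing. Taking $m=\lceil1/b\rceil\le2/b$, we have $c^m\le1/2$. Hence $\mathcal L\ge\frac b2f(1/2)$.

It remains to compare $f(1/2)$ with $f(0)$. The function $G$ is order-reversing, because inversion is order-reversing and $\mathrm{tr}(BZBZ)$ is increasing in $Z\ge0$. Also $G(\alpha Y)=G(Y)/\alpha$ for $\alpha>0$.

The map $E_g$ is a uniform average of at most 16 Pauli conjugations, including the identity. So $X\le16E_gX$, and therefore $X\le16X_s$. It follows that
$$
X_{(1+s)/2}=\tfrac12(X+X_s)\le\tfrac{17}2X_s .
$$
Consequently
$$
f(1/2)=\frac14\int_0^1(1-s)\,G(X_{(1+s)/2})\,ds\ge\frac{f(0)}{34}.
$$
This gives $\mathcal L\ge bf(0)/68$. ∎

Let $E$ be the product of the maps $E_g$ over a layer. It acts on all $n$ qubits and does not depend on the layer. Define
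$$
\mathcal I(X)=h(X)-h(EX).
$$

**Lemma 6 (one layer).** If $\Lambda$ is the product of the maps $\Lambda_g$ over a layer, then $\mathbb E\,\mathcal I(\Lambda X)\le(1-\kappa)\,\mathcal I(X)$ for all $X\ge0$.

*Proof.* Again assume $X>0$. Number the gates $1,\dots,m$. Maps belonging to different gates commute. Put
$$
Z_j=E_{j+1}\cdots E_mX,\qquad Y_j=\Lambda_1\cdots\Lambda_{j-1}Z_j .
$$
Then $E_1Y_1=EX$, $\Lambda_mY_m=\Lambda X$, and $\Lambda_jY_j=E_{j+1}Y_{j+1}$ for $j<m$. Also, $Y_j$ is independent of $\Lambda_j$. Telescoping, then applying Lemma 5, and then applying (3) to the gates $1,\dots,j-1$, we get
$$
\begin{aligned}
\mathbb E\,h(\Lambda X)-h(EX)&=\sum_j\mathbb E\,[h(\Lambda_jY_j)-h(E_jY_j)]\\
&\le(1-\kappa)\sum_j\mathbb E\,\bar D(Y_j\|E_jY_j)\\
&\le(1-\kappa)\sum_j\bar D(Z_j\|E_jZ_j)=(1-\kappa)\,\mathcal I(X).
\end{aligned}
$$
Finally, convexity of $h$ and (2) give $\mathbb E\,h(E\Lambda X)\ge h(EX)$. ∎

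**Proof of Theorem 1.** Write $\Phi=\Psi\,\mathcal U_1$. Then $\Psi^*$ is a product of $L-1$ independent layer maps of the form in Lemma 6. Let $\Omega$ be the maximally entangled state of the qubits and a reference copy $R$, and set
$$
\omega=(\Psi^*\otimes\mathrm{id})(\Omega).
$$
For every operator $Y$ on the qubits,
$$
\mathrm{Tr}_{\rm qubits}[(Y\otimes I)\,\omega]=2^{-n}\Psi(Y)^{\mathsf T}. \tag{5}
$$
In particular, $\omega$ is a state and $\omega_R=\Psi(I/2^n)^{\mathsf T}$. Since $\mathcal I(4^n\Omega)=2n\ln2$, Lemma 6 gives
$$
\mathbb E\,D(\omega\,\|\,2^{-n}I\otimes\omega_R)=\mathbb E\,\mathcal I(4^n\omega)\le2n\ln2\,(1-\kappa)^{L-1}. \tag{6}
$$

Fix $\Psi$. Because $\mathbb E\,\mathcal U_1(\rho)=I/2^n$, the operators $2^n\mathcal U_1(\rho)$, weighted by the law of $\mathcal U_1$, form a POVM on the qubits. Apply it to both states in (6).

In both cases the outcome has the law of $\mathcal U_1$. By (5), the conditional states on $R$ are $\Phi(\rho)^{\mathsf T}$ and $\Phi(I/2^n)^{\mathsf T}$ respectively. Data processing gives the first claim. The second follows from Pinsker's inequality, Jensen's inequality and the triangle inequality. ∎

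**Proof of Corollary 2.** Keep only the last
$$
m=\min\{L,\ 1+\lceil136\,b^{-1}\ln(4\sqrt n/\varepsilon)\rceil\}
$$
layers, applied to the same product input. Conditioning on the discarded layers, Theorem 1 shows that this changes $p$ by at most $\varepsilon/2$ in expected total variation.

Every marginal of the shortened circuit is a tensor network with $O(m)$ bonds of bounded dimension across each spatial cut. Contracting along the line computes it in time $\mathrm{poly}(n)\,2^{O(m)}$. Sample the bits one at a time from these marginals. ∎

## 4. A block expansion

We now turn to Theorem 3. Fix $d$ and define the constants
$$
\Delta=2d,\qquad H=4\Delta^2,\qquad \delta=H^{-14},\qquad \eta=\tfrac12\delta^{\Delta+1}.
$$
Let $r_0$ be a sufficiently large integer, depending only on $d$. Put
$$
r=\max\{r_0,\lceil2\log_2(1/b)\rceil\},\qquad \ell=r^2,\qquad \theta=2^{-r/2},\qquad \tau_d=2^{-r_0/2}.
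$$
Assume $\tau\le\tau_d$ and $L\ge1+r/b$. Then
$$
b^{-1}\le2^{r/2},\qquad a/b\le\tau\le5\theta,\qquad e^{-b(L-1)/2}\le\theta. \tag{7}
$$
The bound $\tau\le 5\theta$ is immediate if $r=r_0$. Otherwise $b<\sqrt2\,\theta$, and it follows from Lemma 4.

Partition $\mathbb Z^d$ into cubic *cells* of side $r$, and group these into cubic *blocks* of side $\ell$. Let $\mathcal B$ be the set of blocks that contain qubits. Two blocks are adjacent if they share a face, so the degree is at most $\Delta$. For $\Gamma\subseteq\mathcal B$, let $\Gamma^+$ consist of $\Gamma$ and its neighbours. Our choice of $\eta$ ensures that
$$
(2\eta)^{|\Gamma|}\le\delta^{|\Gamma^+|}. \tag{8}
$$

Let $q(x)=\mathrm{tr}\,F_x$, a probability distribution on $\{0,1\}$. Then $F_x/q(x)=I+u_x\cdot\sigma$ with $|u_x|\le1$. Fix a set $J$ of qubits and outcomes $x_J$. Let
$$
O=\bigotimes_{j\in J}\frac{F_{x_j}}{q(x_j)},
$$
with identity factors outside $J$.

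A *Pauli path* is a sequence $(P_s^-,P_s^+)_{s=1}^L$ of $n$-qubit Pauli strings, placed just before and just after each gate layer. For the product input $\rho$, its amplitude is
$$
\mathrm{Tr}(\rho P_1^-)\ \prod_{s=1}^L\mathrm{tr}\big(P_s^+\mathcal U_s(P_s^-)\big)\ \prod_{s=1}^{L-1}\mathrm{tr}\big(P_{s+1}^-\mathcal N^{\otimes n}(P_s^+)\big)\ \mathrm{tr}(OP_L^+).
$$
Its *footprint* is the set of blocks in which it is non-identity at some time. Let $w(\Gamma)$ be the sum of the amplitudes of all paths with footprint exactly $\Gamma$, and put
$$
Z(S)=\sum_{\Gamma\subseteq S}w(\Gamma).
$$
We use three properties.

**(P1) Locality and factorization.** An amplitude is a product of local factors, each equal to 1 when its Pauli arguments are identities. So $w(\emptyset)=1$, and $w(\Gamma)$ depends only on the gates touching $\Gamma$ and the outcomes in $\Gamma$. If $\Gamma_1^+\cap\Gamma_2=\emptyset$, then $w(\Gamma_1\cup\Gamma_2)=w(\Gamma_1)w(\Gamma_2)$.

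**(P2) Positivity.** Modify the circuit by completely depolarizing all qubits outside $S$ before and after every gate layer. This deletes exactly the paths whose footprint is not contained in $S$. Hence $Z(S)\prod_{j\in J}q(x_j)$ is the probability of $x_J$ in the modified circuit. In particular, $Z(S)\ge0$, and for fixed gates its average over $x_J\sim q^{\otimes J}$ is 1. For $S=\mathcal B$, this probability is $p(x_J)$.

**(P3) Computability.** To compute $Z(S)$, simulate the density matrix of the qubits in $S$, using a temporary maximally mixed qubit for each gate that crosses the boundary. By inclusion–exclusion, every $w(\Gamma)$ with $|\Gamma|\le k$ can be computed to accuracy $2^{-O(k)}$ in time $\mathrm{poly}(L)\,2^{O(k\ell^d)}$.

## 5. The weights are small in mean square

**Proposition 7.** If $r_0$ is large enough, then for all $J$, $x_J$ and $\Gamma\subseteq\mathcal B$,
$$
\mathbb E\,w(\Gamma)^2\le\eta^{2|\Gamma|}.
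$$

*Proof.* Assume $\Gamma\ne\emptyset$. Let $V$ be the set of qubits in $\Gamma$, so that $|V|\le\ell^d|\Gamma|$.

**Step 1: a particle system.** Make the following independent random choices, with probability and expectation denoted by $\mathbf P$ and $\mathbf E$.

- Each gate $g$ chooses a nonempty set $K_g\subseteq g$ with probability $3^{|K_g|}/(4^{|g|}-1)$. For a pair, each singleton has probability $1/5$ and the whole pair has probability $3/5$.
- Each noise location is marked *pass*, *absorb* or *kill*, with probabilities $\lambda$, $a$ and $b$.
- Each input location is marked *absorb* or *kill*, with probabilities $1/3$ and $2/3$.

Place particles on a set $A$ of output qubits and move backward through the circuit. If a gate $g$ contains at least one particle, replace its particles by one on each site of $K_g$. A particle continues through a pass mark and disappears at either of the other marks.

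Call $A$ *safe* if no particle ever meets a kill mark. The process started from $A$ is the union of the processes started from its elements.

By (1), amplitudes of distinct Pauli paths are orthogonal. Fix the supports of all the strings $P_s^\pm$, and sum the mean squared amplitudes over the non-identity labels. The nontrivial local factors are as follows.

- A gate occupied on both sides contributes $1/(4^{|g|}-1)$. A gate occupied on only one side contributes 0.
- A noise location contributes $3\lambda$ if occupied on both sides, $3a$ if occupied only on its later side, and 0 if occupied only on its earlier side.
- An occupied input or output contributes at most 1.

Move a factor 3 from each occupied wire entering a gate to that gate. The product is then at most the probability that the particle system follows these supports and meets no kill mark. Therefore
$$
\mathbb E\,w(\Gamma)^2\le\sum_{A\subseteq V}\mathbf P(A\text{ is safe and visits exactly the blocks of }\Gamma).
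$$

Let $\nu$ be the set of $i\in V$ whose process is safe and stays in $V$. Every $A$ counted above is a subset of $\nu$. Let $\mathcal E$ be the event that some safe $A\subseteq V$ visits every block of $\Gamma$. By Cauchy–Schwarz,
$$
\mathbb E\,w(\Gamma)^2\le\mathbf E\big[2^{|\nu|}1_{\mathcal E}\big]\le\big(\mathbf E\,4^{|\nu|}\big)^{1/2}\,\mathbf P(\mathcal E)^{1/2}. \tag{9}
$$

**Step 2: the exponential moment.** Define $\nu_s^-$ and $\nu_s^+$ in the same way as $\nu$, for particles started just before and just after gate layer $s$. Then $\nu=\nu_L^+$ and $\mathbf E\,4^{|\nu_1^-|}=2^{|V|}$.

At a gate $g$, the set $\nu_s^+\cap g$ is empty unless $K_g\subseteq\nu_s^-$. If $g$ is a pair with exactly one site in $\nu_s^-$, the conditional mean of $4^{|\nu_s^+\cap g|}$ is at most $\frac15\cdot16+\frac45=4$. In the other cases the count cannot increase. By independence of the gates,
$$
\mathbf E\,4^{|\nu_s^+|}\le\mathbf E\,4^{|\nu_s^-|}.
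$$

At a noise layer, a site of $\nu_s^+$ belongs to $\nu_{s+1}^-$ with probability $1-b$. Any other site of $V$ does so with probability $a$. Thus
$$
\mathbf E\big[4^{|\nu_{s+1}^-|}\,\big|\,\nu_s^+\big]\le(1+3a)^{|V|}(4-3b)^{|\nu_s^+|}.
$$
We have $4-3b\le4^{1-b/2}$. Writing $\mu_s=\ln\mathbf E\,4^{|\nu_s^-|}$, Jensen's inequality gives
$$
\mu_{s+1}\le3a|V|+(1-b/2)\mu_s .
$$
By (7), for large $r_0$,
$$
\ln\mathbf E\,4^{|\nu|}\le|V|\big(6a/b+e^{-b(L-1)/2}\big)\le31\,\theta\,\ell^d|\Gamma|\le|\Gamma|. \tag{10}
$$

**Step 3: one tagged particle.** Tag a particle at a site $o$, at any time. At each two-qubit gate, move the tag to the site nearer to $o$ in $\ell^1$ distance if that site is in $K_g$. Otherwise move it to the other site. The tag always sits on a particle. Stop it when it is absorbed, is killed, or reaches distance $r$ from $o$.

First ignore the marks and the stopping rule. The two sites of a pair have distances from $o$ that differ by one, and the tag chooses the nearer site with probability $4/5$. Hence every layer preserves the measure $y\mapsto4^{-|y-o|_1}$. This measure dominates the point mass at $o$. So at every time, the tag is at $y$ with probability at most $4^{-|y-o|_1}$.

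The marks are independent of this motion. There are three ways for the tag to stop without being killed.

- It reaches distance $r$. To do so at its $j$th gate layer, it must pass at least $j-1$ marks. For large $r_0$, the total probability is at most
$$
\sum_{j\ge1}\lambda^{j-1}(2r+1)^d4^{-r}\le b^{-1}(2r+1)^d4^{-r}\le\theta .
$$
- It is absorbed at a noise location. This has probability at most $a/(a+b)\le5\theta$.
- It is absorbed at the input. This has probability at most $1/3$. For a tag started at the output, it has probability at most $\lambda^{L-1}\le\theta$.

Thus any tag avoids being killed with probability at most $1/2$. A tag started at the output does so with probability at most $7\theta$.

**Step 4: many tags.** Fix $A$. Colour the cells by their coordinates modulo 3, and fix one of the $3^d$ colours. When a cell of this colour first contains a particle, tag its lexicographically first particle. Let $N$ be the number of cells of this colour ever visited, and let $N_0$ be the number that meet $A$.

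Reveal the random choices one gate layer or mark layer at a time, going backward. For each tag $c$ created so far, let $\xi_c$ be the conditional probability that it is never killed. This depends only on the present state of that tag and the time.

The origins of different tags are more than $2r$ apart. So at each step, the running tags use different gates or marks, and move independently. The conditional mean of $\prod_c\xi_c$ over the existing tags is therefore unchanged by the step. Creating a tag multiplies $\prod_c(2\xi_c)$ by at most 1, by Step 3. Hence $\prod_c(2\xi_c)$ is a nonnegative supermartingale.

Its initial value is at most $(14\theta)^{N_0}\le2^{-rN_0/4}$. If $A$ is safe, its final value is $2^N$. Markov's inequality gives, for every $u$,
$$
\mathbf P\big(A\text{ is safe and }N+rN_0/4\ge u\big)\le2^{-u}. \tag{11}
$$

**Step 5: geometry.** Suppose that $A$ meets $m_0$ cells, and that its process visits $m$ cells and every block of $\Gamma$. The visited cells form at most $m_0$ connected components.

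A component with $m'$ cells is covered by a walk with at most $2m'$ terms. Cut the walk into at most $1+2m'/r$ pieces with at most $r$ terms each. Each piece meets at most $2^d$ blocks. Therefore
$$
|\Gamma|\le2^d(m_0+2m/r).
$$
It follows that $m+rm_0/4\ge2^{-d}r|\Gamma|/4$. So some colour has $N+rN_0/4\ge\beta r|\Gamma|$, where $\beta=6^{-d}/4$.

If $\mathcal E$ occurs, it has a witness $A$ with $|A|\le|\Gamma|$, obtained by keeping one starting particle for each block. There are at most $(e\ell^d)^{|\Gamma|}$ such subsets of $V$. By (11) and a union bound,
$$
\mathbf P(\mathcal E)\le(e\,r^{2d})^{|\Gamma|}\,3^d\,2^{-\beta r|\Gamma|}.
$$
Together with (9) and (10), this gives
$$
\mathbb E\,w(\Gamma)^2\le\big(e^2\,3^d\,r^{2d}\,2^{-\beta r}\big)^{|\Gamma|/2}.
$$
Choose $r_0$ so that the bracket is at most $\eta^4$ for all $r\ge r_0$. ∎

## 6. Conditional probabilities from a linear program

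Fix a set $J$ of qubits and a qubit $i\notin J$. Let $\pi=p(x_i=0\mid x_J)$. Write $\mathbb E_p$ for the average over the gates and over $x_J\sim p$. Write $\mathbb E_q$ for the average over the gates and over independent outcomes $x_J\sim q^{\otimes J}$.

**Proposition 8.** For every $k\ge1$, a deterministic algorithm with running time $\mathrm{poly}(n,L)\,2^{O(k\ell^d)}$ computes $\hat\pi\in[0,1]$ such that
$$
\mathbb E_p|\hat\pi-\pi|\le6H^{14-k}.
$$
It reads only those outcomes $x_j$ with $|j-i|_\infty<k\ell$.

*Proof.* Let $v$ be the block containing $i$. Let $w$ and $Z$ refer to $x_J$. Let $w'$ denote the weights for $x_J$ together with $x_i=0$. Then $w'(\Gamma)=w(\Gamma)$ whenever $v\notin\Gamma$. Define
$$
z_S=Z(\mathcal B\setminus S)/Z(\mathcal B).
$$
Under the true law the denominator is almost surely positive. We have $z_\emptyset=1$ and $z_S\ge0$.

**Step 1: linear identities.** For $S\subseteq S'$, let $\mathcal G(S,S')$ be the family of sets $\Gamma\subseteq\mathcal B\setminus S$ all of whose connected components meet $S'$. This family includes the empty set.

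Every subset of $\mathcal B\setminus S$ splits uniquely into such a $\Gamma$ and an arbitrary subset of $\mathcal B\setminus(S'\cup\Gamma^+)$. By (P1) and (P2),
$$
z_S=\sum_{\Gamma\in\mathcal G(S,S')}w(\Gamma)\,z_{S'\cup\Gamma^+}, \tag{12}
$$
$$
\pi=q(0)\sum_{\Gamma\in\mathcal G(\emptyset,\{v\})}w'(\Gamma)\,z_{\{v\}\cup\Gamma^+}. \tag{13}
$$
If $S'$ is connected, then so is each $S'\cup\Gamma^+$.

**Step 2: estimates under the true law.** For $\Gamma\subseteq S$, we claim that
$$
\mathbb E_p\big[|w(\Gamma)|\,z_S\big]\le\eta^{|\Gamma|},\qquad
\mathbb E_p|w(\Gamma)|\le(2\eta)^{|\Gamma|}. \tag{14}
$$
The same bounds hold for $w'$, with the same proof.

The true law has density $Z(\mathcal B)$ with respect to the reference law. So the first expectation is at most $\mathbb E_q[|w(\Gamma)|\,Z(\mathcal B\setminus S)]$. For fixed gates, these two factors depend on disjoint sets of outcomes, and the second has mean 1 by (P2). Proposition 7 gives the first bound.

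For the second bound, expand $Z(\mathcal B)$ into paths. A path whose footprint leaves $\Gamma^+$ is non-identity at some gate that does not touch $\Gamma$. That gate's factor has mean zero, and is independent of the other factors and of $w(\Gamma)$. Hence
$$
\mathbb E_p|w(\Gamma)|=\mathbb E_q\big[Z(\Gamma^+)\,|w(\Gamma)|\big].
$$
By Proposition 7 and the triangle inequality, $Z(\Gamma^+)$ has $L^2$ norm at most $(1+\eta)^{|\Gamma^+|}\le2^{|\Gamma|}$ under the reference law. Cauchy–Schwarz completes the proof of (14).

**Step 3: a good event.** Let $\mathcal C$ be the family of connected sets of at most $k$ blocks that contain $v$. There are at most $\Delta^{2(m-1)}$ connected sets of size $m$ containing $v$, as one sees by walking around a spanning tree. So $|\mathcal C|\le\Delta^{2k}/3$.

Put $M=H^{3k}$. Call $(S,S')$ *admissible* if $S\in\mathcal C\cup\{\emptyset\}$, $S'\in\mathcal C$ and $S\subseteq S'$. The *good event* is defined by the following conditions.

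- **(a)** $z_S\le M$ for all $S\in\mathcal C$.
- **(b)** $|w(\Gamma)|,|w'(\Gamma)|\le M\delta^{|\Gamma^+|}$ whenever $\Gamma\subseteq S\in\mathcal C$.
- **(c)** For each admissible pair, the terms of (12) with $|S'\cup\Gamma^+|>k$ have total absolute value at most $M\delta^{k-|S'|}$. The same holds for (13), with $S'=\{v\}$.

To estimate the sums in (c), group the terms by $m=|S'\cup\Gamma^+|$. There are at most $\Delta^{2m}2^m\le H^m$ terms for each $m$, and each has $|\Gamma^+|\ge m-|S'|$. By (8) and (14), the expected sum is at most
$$
\sum_{m>k}H^m\delta^{m-|S'|}\le H^k\delta^{k-|S'|}.
$$
By this bound, (8), (14) and Markov's inequality, each condition in (a)–(c) fails with probability at most $H^k/M$. There are at most $5\cdot 2^k|\mathcal C|\le H^k$ conditions. So the good event has probability at least $1-H^{-k}$.

**Step 4: the algorithm.** Let $\sum^{*}$ denote a sum restricted to $|S'\cup\Gamma^+|\le k$. Set $y_\emptyset=1$. We seek numbers $y_S\in[0,M]$, for $S\in\mathcal C$, such that every admissible pair satisfies
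$$
\Big|\,y_S-\sum_{\Gamma\in\mathcal G(S,S')}^{*}w(\Gamma)\,y_{S'\cup\Gamma^+}\Big|\le3M\delta^{k-|S'|}. \tag{15}
$$

To find them in finite precision, compute the coefficients to accuracy $H^{-k}\delta^k$ and solve the resulting rational linear program, with 2 in place of 3. Each sum has at most $H^k$ terms, so rounding changes it by at most $M\delta^k$. On the good event, $z$ is therefore feasible for the rounded program, and every solution of that program satisfies (15).

Given a solution $y$, compute
$$
\tilde\pi=q(0)\sum_{\Gamma\in\mathcal G(\emptyset,\{v\})}^{*}w'(\Gamma)\,y_{\{v\}\cup\Gamma^+}
$$
to accuracy $H^{-k}$, and clip the result to $[0,1]$ to obtain $\hat\pi$. If the program is infeasible, output $1/2$.

The program has size $2^{O(k)}$. The running time follows from (P3), and the locality claim follows from (P1).

**Step 5: every solution is accurate.** Work on the good event. For admissible pairs, define
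$$
W(S,S')=y_Sz_{S'}-z_Sy_{S'}.
$$
Then $W(\emptyset,S')=z_{S'}-y_{S'}$ and $W(S',S')=0$. Substituting (15) for $y_S$ and (12) for $z_S$, and using (a) and (c), gives
$$
|W(S,S')|\le4M^2\delta^{k-|S'|}+\sum_{\Gamma\in\mathcal G(S,S')}^{*}|w(\Gamma)|\,\big|W(S',S'\cup\Gamma^+)\big|. \tag{16}
$$

Iterating (16) produces *chains* $(\Gamma_0,\dots,\Gamma_{j-1})$, with $j\ge1$, defined as follows. Start with
$$
S_0=\emptyset,\qquad \Gamma_0\in\mathcal G(\emptyset,\{v\}),\qquad S_1=\{v\}\cup\Gamma_0^+.
$$
For $1\le l<j$, require
$$
\Gamma_l\in\mathcal G(S_{l-1},S_l),\qquad S_{l+1}=S_l\cup\Gamma_l^+\supsetneq S_l .
$$
Finally, require $|S_j|\le k$. The sets increase strictly, so the iteration terminates. From (13), (c) and (16),
$$
|\tilde\pi-\pi|\le M\delta^{k-1}+4M^2\sum_{\rm chains}\delta^{k-|S_j|}\,|w'(\Gamma_0)|\prod_{l=1}^{j-1}|w(\Gamma_l)|. \tag{17}
$$

For $l\ge2$, the set $\Gamma_l$ avoids
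$$
S_{l-1}=\{v\}\cup\Gamma_0^+\cup\dots\cup\Gamma_{l-2}^+ .
$$
So sets $\Gamma_l$ whose indices have the same parity are disjoint and non-adjacent. Let $\Gamma_{\rm ev}$ and $\Gamma_{\rm odd}$ be their two unions. By (P1) and (b),
$$
|w'(\Gamma_0)|\prod_{l=1}^{j-1}|w(\Gamma_l)|=|w'(\Gamma_{\rm ev})|\,|w(\Gamma_{\rm odd})|\le M^2\delta^{|S_j|-1},
$$
because $S_j=\{v\}\cup\Gamma_{\rm ev}^+\cup\Gamma_{\rm odd}^+$.

The pair $(\Gamma_{\rm ev},\Gamma_{\rm odd})$ determines the chain. First, $\Gamma_0$ is the component of $\Gamma_{\rm ev}$ containing $v$, or is empty if there is none. Then, inductively, $\Gamma_l$ consists of the unused components of the correct parity that meet $S_l$. The chain ends when all components have been used.

Both unions lie in $S_j\in\mathcal C$. So there are at most $4^k|\mathcal C|\le H^k$ chains, and (17) gives
$$
|\tilde\pi-\pi|\le5H^kM^4\delta^{k-1}=5H^{14-k}.
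$$
Rounding adds at most $H^{-k}$, and clipping does not increase the error. The complement of the good event contributes at most $H^{-k}$ to the expectation. ∎

## 7. Proof of Theorem 3

We have $r=O_d(\ln(2/b))$ and $\ell=O_d(\ln^2(2/b))$. For a suitable $C_d$, the hypotheses of the theorem therefore imply those of Section 4.

**Sampling.** Order the qubits. Draw each bit using the estimate of Proposition 8, with $J$ the set of earlier qubits. Couple this procedure with exact sequential sampling until the first disagreement. This gives
$$
\mathbb E\,\mathrm{TV}(p,\hat p)\le\sum_{i=1}^n\mathbb E_p|\hat\pi_i-\pi_i|\le6nH^{14-k}.
$$
Take $k=14+\lceil\log_H(6n/\varepsilon)\rceil$. The error is at most $\varepsilon$, and the running time is $\mathrm{poly}(L)\,(n/\varepsilon)^{O_d(\ell^d)}$.

**Conditional mutual information.** Use the $\ell^\infty$ distance; other norms change only $C_d$. Put $k=\lfloor\mathrm{dist}(A,C)/\ell\rfloor$. If $k=0$, the claim follows from $I_p(A:C\mid B)\le|A|\ln2$.

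Otherwise, order $A$ and use the chain rule
$$
I_p(A:C\mid B)=\sum_{i\in A}I_p(i:C\mid B\cup A_{<i}).
$$
For each $i$, apply Proposition 8 with $J=B\cup C\cup A_{<i}$. The estimate $\hat\pi$ does not depend on $x_C$. Let $\bar\pi=p(x_i=0\mid x_{B\cup A_{<i}})$, which is the conditional mean of $\pi$ given the gates and $x_{B\cup A_{<i}}$. Then
$$
\mathbb E_p|\pi-\bar\pi|\le2\,\mathbb E_p|\pi-\hat\pi|\le12H^{14-k}.
$$
The binary entropy satisfies $|h_2(u)-h_2(u')|\le2\sqrt{|u-u'|}$. Hence
$$
\mathbb E\,I_p(i:C\mid B\cup A_{<i})=\mathbb E_p\big[h_2(\bar\pi)-h_2(\pi)\big]\le2\sqrt{12}\,H^{7-k/2}.
$$
Summing over $i\in A$ proves the claim. ∎
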